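\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\hH}{\widehat H}
\newcommand{\hG}{\widehat G}
\newcommand{\hv}{\hat v}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[An arithmetic criterion for localization on $\Z^d$]{Localization and reducibility for multi-frequency quasiperiodic operators: a necessary and sufficient arithmetic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge2$, we determine all frequency vectors $\alpha$ for which the almost Mathieu operator on $\Z^d$ is localized at large coupling, and all those for which Eliasson's theorem holds. Both answers are given by one exponent $\gamma(\alpha)$, which averages $\ln(1/\|k\cdot\alpha\|)$ over connected subsets of the lattice and equals $\beta(\alpha)$ when $d=1$. The Brjuno condition turns out not to be necessary.
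\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha\in\T^d$, with $1,\alpha_1,\dots,\alpha_d$ rationally independent. We are concerned with the almost Mathieu operator on $\Z^d$,
\begin{align}\label{amo}
(\mathcal H_{\lambda,\alpha,\theta}u)_k=\sum_{|l-k|=1}u_l+2\lambda\cos2\pi(\theta+k\cdot\alpha)\,u_k,\qquad\lambda>0,
\end{align}
where $|\cdot|$ is the $\ell^1$ norm, and more generally with the long-range operators
\begin{align}\label{dual}
(\hH(\theta)u)_k=\sum_{l\in\Z^d}\hv(k-l)u_l+2\cos2\pi(\theta+k\cdot\alpha)\,u_k .
\end{align}
Here $v(x)=\sum_k\hv(k)e^{2\pi ik\cdot x}$ is real analytic on $\T^d$. The family (\ref{dual}) is the Aubry dual of the $d$-frequency Schr\"odinger operators on $\ell^2(\Z)$,
\begin{align}\label{schr}
(H(x)\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n .
\end{align}
For $v=\lambda^{-1}\sum_i2\cos2\pi x_i$ we have $\mathcal H_{\lambda,\alpha,\theta}=\lambda\hH(\theta)$.

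For one frequency the role of arithmetic is well understood. Write $\|z\|=\dist(z,\Z)$ and
\begin{align*}
w(k)=\ln\frac1{\|k\cdot\alpha\|},\qquad\beta(\alpha)=\limsup_{|k|\to\infty}\frac{w(k)}{|k|}.
\end{align*}
If $d=1$, the operator (\ref{amo}) has Anderson localization (pure point spectrum with exponentially decaying eigenfunctions) for a.e.\ $\theta$ when $\ln\lambda>\beta(\alpha)$, and singular continuous spectrum when $0<\ln\lambda<\beta(\alpha)$ \cite{ayz,jl}. Han and Jitomirskaya \cite{hj} established the corresponding transition for the extended Harper's model. So on $\Z$, large coupling localizes exactly when $\beta(\alpha)<\infty$.

For $d\ge2$ the known results give sufficient conditions. If $\alpha$ is Diophantine, (\ref{amo}) is localized at large coupling \cite{cd,jk,gy,csz}, and this has recently been extended from the cosine to all analytic potentials \cite{csz2,lwyz}. The counterpart for (\ref{schr}) is Eliasson's theorem \cite{eli,amor}: for small $v$ the cocycle is reducible at almost every energy and the spectrum is purely absolutely continuous. Chavaudret and Marmi \cite{cm} proved reducibility under Brjuno--R\"ussmann conditions. Beyond them, Hou, Wang and Zhou \cite{hwz} obtained some absolutely continuous spectrum for a class of Liouville vectors. In the other direction, Bourgain \cite{b02} showed that the required coupling cannot be uniform in $\alpha$. This leaves the question of what takes the place of $\beta(\alpha)$: for which $\alpha$ do these theorems hold?

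We answer this question for every $\alpha$. An {\it animal} is a finite set $\Gamma\subset\Z^d$ that contains $0$ and is connected by nearest neighbor steps. For $T\ge0$ let
\begin{align}\label{gamma}
\gamma_T(\alpha)=\sup_{\Gamma\ \mathrm{animal}}\ \frac1{\#\Gamma}\sum_{k\in\Gamma\setminus\{0\}}(w(k)-T)_+,\qquad\gamma(\alpha)=\lim_{T\to\infty}\gamma_T(\alpha).
\end{align}
This is a deterministic version of the greedy lattice animal problem \cite{cggk}. Since $\gamma_T\le\gamma_0\le\gamma_T+T$, the numbers $\gamma$ and $\gamma_0$ are finite or infinite together.

\begin{thm}\label{main}
Let $d\ge2$. There are $c,C>0$, depending only on $d$, such that for every rationally independent $\alpha$:
\begin{itemize}
\item if $\ln\lambda\ge C\gamma_0(\alpha)$, then $\mathcal H_{\lambda,\alpha,\theta}$ has Anderson localization for a.e.\ $\theta$;
\item if $\ln\lambda<c\gamma_0(\alpha)-C$, then for every $\theta$ the operator $\mathcal H_{\lambda,\alpha,\theta}$ has no eigenvalues in a neighborhood of the top of its spectrum.
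\end{itemize}
In particular, localization holds for all large $\lambda$ and a.e.\ $\theta$ if $\gamma(\alpha)<\infty$, while the spectrum is not pure point for any $\lambda$ and $\theta$ if $\gamma(\alpha)=\infty$.
\end{thm}

For general $v$, the exponent $\gamma(\alpha)$ is the critical width of analyticity, up to absolute constants. Let $L(E)$ be the Lyapunov exponent of (\ref{schr}), $\Sigma$ its spectrum and $E_*=\max\Sigma$.

\begin{thm}\label{width}
There is an absolute constant $C_0$ with the following properties.
\begin{itemize}
\item If $h>C_0\gamma(\alpha)$, there is $\varepsilon_0>0$ such that whenever $|\hv(k)|\le\varepsilon_0e^{-h|k|}$ for all $k$, the operator $\hH(\theta)$ has Anderson localization for a.e.\ $\theta$. Moreover, the cocycle of $H$ is analytically reducible for a.e.\ $E$ with respect to the density of states, $L\equiv0$ on $\Sigma$, and $H(x)$ has purely absolutely continuous spectrum for a.e.\ $x$.
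\item If $d\ge2$, $0<h<\gamma(\alpha)/200$ and $\hv(k)=\varepsilon e^{-h|k|}$ for $k\ne0$, with any $\varepsilon>0$, then $L>0$ in a neighborhood of $E_*$. In this neighborhood $\hH(\theta)$ has no eigenvalues for any $\theta$, and $H(x)$ has no absolutely continuous spectrum for a.e.\ $x$.
\end{itemize}
\end{thm}

\begin{cor}
Let $d\ge2$. The conclusions of Eliasson's theorem hold at $\alpha$, for all sufficiently small potentials in every strip of analyticity, if and only if $\gamma(\alpha)=0$.
\end{cor}

The last theorem compares $\gamma$ with the classical conditions. Recall that $\alpha$ is {\it Brjuno} if $\sum_nn^{-2}\max_{0<|k|\le n}w(k)<\infty$.

\begin{thm}\label{arith}\
\begin{enumerate}
\item[(i)] $\beta(\alpha)\le\gamma(\alpha)$, with equality if $d=1$.
\item[(ii)] If $\alpha$ is Brjuno, then $\gamma(\alpha)=0$.
\item[(iii)] If $\alpha_1$ is not Brjuno and $\alpha_2$ is Diophantine, then $\gamma(\alpha)=\infty$.
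\item[(iv)] For every $t\ge0$ there is $\alpha\in\T^2$ such that $\alpha_1$ is not Brjuno and $t\le\beta(\alpha)\le\gamma(\alpha)\le130t$.
\end{enumerate}
\end{thm}

\begin{rem}
Thus neither $\beta$ nor the Brjuno condition decides localization on $\Z^d$. By (iv), Eliasson's theorem holds for some non-Brjuno vectors, and (\ref{amo}) is localized at large coupling for some exponentially Liouville ones. By (iii), if we keep $\alpha_1$ in these examples and replace $\alpha_2$ by a Diophantine number, then localization is lost at every coupling.
\end{rem}

Connected sets appear for the following reason. Along a chain of resonant sites the phase slowly drifts away from resonance. On $\Z$ a path has to follow this drift. On $\Z^d$ it may step into another row and reset the phase, and so collect small denominators of many scales at once. Whether it can do so cheaply depends on the position of the resonances and not only on their strength.

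Localization is proved in Section \ref{ppsection} by a multiscale analysis in the spirit of \cite{fs}. From Bourgain \cite{b00} and Cao, Shi and Zhang \cite{csz} we take the idea of following the two roots in $\theta$ of a finite volume determinant. In those arguments some rate of decay is lost at each scale, and the losses have to be summable. Here the rate is recomputed at each scale from a single geometric inequality, Lemma \ref{geom}, and the roots are counted with a parametrix. The converse is proved in Section \ref{absection}. It rests on the fact that above the spectrum the resolvents of $H$ and of $\hH$ both have positive kernels. We bound one principal minor of the resolvent of $\hH$ from above by the size of an animal, and from below by its small denominators. Theorem \ref{arith} is proved in Section \ref{arsection}.

Our thresholds are sharp only up to multiplicative constants, and we do not find the exact critical coupling. We also do not decide whether the continuous spectrum in Theorem \ref{main} is singular, or how far from the edge it extends.

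\section{Preliminaries}

We write $e(t)=e^{2\pi it}$ and $B(k,R)=\{l\in\Z^d:|l-k|\le R\}$, and we use $\|z\|=\dist(z,\Z)$ also for complex $z$. Shifting the energy, we assume $\hv(0)=0$.

\subsection{Animals}
If $\Gamma$ is finite and connected and $k_0\in\Gamma$, then $\Gamma-k_0$ is an animal, so
\begin{align}\label{animal}
\sum_{k\in\Gamma\setminus\{k_0\}}(w(k-k_0)-T)_+\le\gamma_T\,\#\Gamma .
\end{align}
Taking a shortest path from $0$ to $k$ gives
\begin{align}\label{single}
w(k)\le T+\gamma_T(|k|+1).
\end{align}
Also $\gamma_0\ge\frac12\ln2$. Every animal has a {\it tour}, that is, a nearest neighbor walk of length less than $2\#\Gamma$ which starts at $0$ and visits all its points. To get one, walk around a spanning tree.

\subsection{Cocycles and Lyapunov exponent}
The cocycle of $H$ is $(\alpha,S_E)$, with
\begin{align*}
S_E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad L(E)=\lim_{n\to\infty}\frac1n\int\ln\|S_E(x+(n-1)\alpha)\cdots S_E(x)\|\,dx .
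\end{align*}
We call it analytically reducible if it is conjugate, by a real analytic map, to a constant rotation. Let $\cN$ be the density of states measure. Its support is $\Sigma$.

We use three standard facts; see \cite{df}. The Thouless formula states that $L(E)=\int\ln|E-E'|\,d\cN(E')$. For a.e.\ $x$, the operator $H(x)$ has no absolutely continuous spectrum on an open set where $L>0$. The spectral measures of $H(x)$ are purely absolutely continuous on the set of energies at which all solutions are bounded. We also use Bourgain's theorem \cite{b05} that $L$ is continuous in $E$, for every analytic $v$ and every rationally independent $\alpha$.

\subsection{Aubry duality}
All the operators $H(x)$ and $\hH(\theta)$ have the same spectrum $\Sigma$, and
\begin{align}\label{dos}
\int f\,d\cN=\int_{\T^d}\langle\delta_0,f(H(x))\delta_0\rangle\,dx=\int_\T\langle\delta_0,f(\hH(\theta))\delta_0\rangle\,d\theta
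\end{align}
for bounded Borel $f$; see \cite{jk}. The next lemma is also standard \cite{puig}.

\begin{lemma}\label{bloch}
If $\hH(\theta)u=Eu$ with $0\ne u\in\ell^2(\Z^d)$, then $L(E)=0$. If moreover $u$ decays exponentially and $2\theta\notin\Z^d\cdot\alpha+\Z$, then $(\alpha,S_E)$ is analytically reducible.
\end{lemma}

\begin{proof}
Let $f(x)=\sum u_ke(k\cdot x)$ and $U(x)=(f(x),e(-\theta)f(x-\alpha))^T$. Then $S_E(x)U(x)=e(\theta)U(x+\alpha)$. By ergodicity $U\neq0$ a.e., and by recurrence the orbit of $U(x)$ neither grows nor decays exponentially. Oseledets' theorem gives $L(E)=0$.

The function $\det(U,\overline U)$ is invariant, hence constant. If it vanished, then $\overline U=\phi U$ with $|\phi|=1$ and $\phi(x+\alpha)=e(2\theta)\phi(x)$, which forces $2\theta\in\Z^d\cdot\alpha+\Z$. So $(\operatorname{Re}U,\operatorname{Im}U)$ is the required conjugacy.
\end{proof}

\section{Pure point spectrum. Proof of the first parts of Theorems \ref{main} and \ref{width}}\label{ppsection}

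Set $C_0=10^{11}$. We will prove the following statement, which is valid for all $d\ge1$.

\begin{thm}\label{loc}
Let $h>0$ and $T\ge0$ satisfy $\gamma_T(\alpha)\le h/C_0$, and put $W=4T+h+100+2d\ln(1+12/h)$. Suppose that $|\hv(k)|\le e^{-5W-h|k|}$ for $k\neq0$, and that
\begin{align}\label{phase}
\inf_{k\in\Z^d}e^{h|k|/C_0}\|2\theta+k\cdot\alpha\|>0 .
\end{align}
Then every polynomially bounded solution of $\hH(\theta)u=Eu$, $E\in\R$, is $O(e^{-h|k|/10})$.
\end{thm}

\subsection{Preparation}
Fix $E$. Let $M=2000$ and
\begin{align*}
\delta_j=\exp(-M^{j-1}W)\quad(j\ge1),\qquad R_j=\frac{100}h\ln\frac1{\delta_{j+1}}\quad(j\ge0).
\end{align*}
Thus $\delta_{j+1}=\delta_j^M$, $R_{j+1}=MR_j$, $R_0\ge100$ and $e^{-hR_j}=\delta_{j+1}^{100}$. The sum $\kappa=\sum_ke^{-h|k|/6}$ is at most $(1+12/h)^d$, so $2\kappa^2\le\delta_1^{-1}$. By (\ref{single}), for $0<|k|\le12R_{j+1}$ we have $w(k)\le W/4+1300M^2C_0^{-1}\ln(1/\delta_j)$. Hence, for $j\ge1$,
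\begin{align}\label{sep}
\|k\cdot\alpha\|\ge\delta_j^{1/2}\qquad\text{if }0<|k|\le12R_{j+1}.
\end{align}

For finite $\Lambda\subset\Z^d$ and $z\in\C$, let $\hH_\Lambda(z)$ be the restriction of $\hH(z)$ to $\Lambda$, and let
\[
D_\Lambda(z)=\det(\hH_\Lambda(z)-E),\qquad G_\Lambda(z)=(\hH_\Lambda(z)-E)^{-1}.
\]
Since the cosine is even, for $\sigma=\pm1$,
\begin{align}\label{cov}
\hH_{k+\sigma\Lambda}(z)\ \text{ is }\ \hH_\Lambda(\sigma(z+k\cdot\alpha)),\ \text{ up to relabeling and transposition}.
\end{align}

\begin{prop}\label{msa}
There are points $\zeta_{j+1}\in\C$, finite sets $Q_j\subset\Z^d$ and lists $Z_j$ of points of $\C/\Z$, $j\ge0$, with the following properties.
\begin{enumerate}
\item[(a)] $Q_0=\{0\}$. For $j\ge1$, $B(0,R_j)\subset Q_j\subset B(0,4R_j)$ and $|\zeta_{j+1}-\zeta_j|\le\delta_j$.
\item[(b)] Either $Z_j=(\zeta_{j+1})$, or $Z_j=(\zeta_{j+1},-\zeta_{j+1}-m_j\cdot\alpha)$ with $|m_j|\le2R_j$ and $Q_j=m_j-Q_j$.
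\item[(c)] Let $\Delta_0=\C/\Z$ and $\Delta_j=\{z\in\C/\Z:\|z-\zeta_j\|\le2\delta_j\}$ for $j\ge1$. The zeros of $D_{Q_j}$ in $\Delta_j$, with multiplicities, form a sublist of $Z_j$. If $z\in\Delta_j$ and $\dist(z,Z_j)\ge\delta_{j+1}/2$, then
\begin{align}\label{green}
|G_{Q_j}(z;a,b)|\le\delta_{j+1}^{-3}e^{-h|a-b|/2},\qquad a,b\in Q_j .
\end{align}
\end{enumerate}
\end{prop}

For $j=0$, choose $\zeta_1$ with $2\cos2\pi\zeta_1=E$, and let $m_0=0$, $Z_0=(\zeta_1,-\zeta_1)$. Since $|\sin\pi z|\ge2\|z\|$, we have $|2\cos2\pi z-E|\ge16\|z-\zeta_1\|\|z+\zeta_1\|$, and (c) follows.

For the rest of this subsection, assume that the proposition holds for $j\le s$, and fix a base point $z_0\in\C$.

A pair $(k,\sigma)\in\Z^d\times\{\pm1\}$ is {\it $j$-resonant} at $z_0$ if $\|\sigma(z_0+k\cdot\alpha)-\zeta_j\|<\delta_j$. We call $k+\sigma Q_j$ a {\it block of level $j$}. Given such a block, we attach to the first entry of $Z_j$ the pair $(k',\sigma')=(k,\sigma)$, and to the second entry, if there is one, the pair $(k',\sigma')=(k+\sigma m_j,-\sigma)$. By (b), if $(k',\sigma')$ is attached to the entry $\xi$, then for all $z$
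\begin{align}\label{attach}
\|\sigma(z+k\cdot\alpha)-\xi\|=\|\sigma'(z+k'\cdot\alpha)-\zeta_{j+1}\|,\qquad k'\in k'+\sigma'Q_j=k+\sigma Q_j .
\end{align}

We now assign a block $U(a)$ to each site $a$. Start with $j=0$ and $(k,\sigma)=(a,1)$. If $j=s$, or if $\dist(\sigma(z_0+k\cdot\alpha),Z_j)\ge\delta_{j+1}$, stop and set $U(a)=k+\sigma Q_j$. Otherwise replace $(k,\sigma)$ by the pair attached to an entry of $Z_j$ at distance less than $\delta_{j+1}$, increase $j$ by one, and repeat.

At stage $j\ge1$ the current pair is $j$-resonant, and $|k-a|\le\sum_{i<j}2R_i\le3R_{j-1}$. So if $U(a)$ has level $j\ge1$, it contains $B(a,R_j/2)$. We say that $U(a)=k+\sigma Q_j$ is {\it regular} at $z$ if the point $\sigma(z+k\cdot\alpha)$ lies in $\Delta_j$ at distance at least $\delta_{j+1}/2$ from $Z_j$. By (\ref{cov}), the bound (\ref{green}) then holds for $G_{U(a)}(z)$.

Finally we define a pseudometric $\rho$ on $\Z^d$. A move from $a$ to $b$ is free if both points lie in a ball $B(k,4R_j)$, where $1\le j\le s$ and $(k,\sigma)$ is $j$-resonant at $z_0$ for some $\sigma$. Any other move costs $|a-b|$. Let $\rho(a,b)$ be the least total cost of a chain of moves from $a$ to $b$. Note that $\rho(a,b)=0$ for $b\in U(a)$. The following lemma is where the full strength of (\ref{gamma}) is used.

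\begin{lemma}\label{geom}
$\rho(a,b)\ge\frac34|a-b|-17R_s$.
\end{lemma}

\begin{proof}
For a center $k$ of one of the above balls, let $j(k)\le s$ be the largest level at which it is resonant, and let $\sigma(k)$ be a corresponding sign. Take an optimal chain. We may assume that each free move takes place in a ball $B(k,4R_{j(k)})$. We may also assume that no center is used twice, since we can go directly from the start of its first move to the end of its last one. Let $F$ be the set of centers used.

Replace each paid move by a shortest lattice path, and each free move by a path of length at most $8R_{j(k)}$ through its center. We get a connected set $\Gamma\supset F\cup\{a,b\}$ with
\begin{align}\label{size}
\#\Gamma-1\le\rho(a,b)+8\sum_{k\in F}R_{j(k)} .
\end{align}
By (a), $\|\sigma(k)(z_0+k\cdot\alpha)-\zeta_s\|\le3\delta_{j(k)}$ for $k\in F$. Among the centers in $F$ of a given sign, let $k_0$ have the largest level. Any other center $k$ of that sign satisfies $\|(k-k_0)\cdot\alpha\|\le6\delta_{j(k)}$, whence
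\[
w(k-k_0)-T\ge\frac12\ln\frac1{\delta_{j(k)}}=\frac{hR_{j(k)}}{200M}.
\]
Applying (\ref{animal}) for each sign, we obtain
\[
\sum_{k\in F}R_{j(k)}\le2R_s+\frac{400M}{C_0}\#\Gamma\le2R_s+\frac{\#\Gamma}{32}.
\]
Insert this in (\ref{size}) and use $\#\Gamma\ge|a-b|$.
\end{proof}

If $U(a)$ is regular at $z$, let $P(a,b)=G_{U(a)}(z;a,b)$ for $b\in U(a)$, and let
\[
K(a,b')=\sum_{b\in U(a)}G_{U(a)}(z;a,b)\,\hv(b-b')\qquad\text{for }b'\notin U(a).
\]
All other entries in row $a$ of $P$ and $K$ are zero.

\begin{lemma}\label{param}
If $U(a)$ is regular at $z$, then
\begin{align}\label{contr}
\sum_{b'}|K(a,b')|\,e^{\frac23h\rho(a,b')}\le\frac12 .
\end{align}
If $\Lambda$ is finite, and for every $a\in\Lambda$ the block $U(a)$ is contained in $\Lambda$ and regular at $z$, then $P(\hH_\Lambda(z)-E)=I+K$ on $\Lambda$, $D_\Lambda(z)\neq0$, and
\begin{align}\label{glue}
|G_\Lambda(z;a,b)|\le\delta_{s+1}^{-1204}e^{-h|a-b|/2}.
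\end{align}
\end{lemma}

\begin{proof}
Let $j$ be the level of $U(a)$. For $b\in U(a)$ we have $\rho(a,b')\le|b-b'|$. So the sum in (\ref{contr}) is at most
\[
\delta_{j+1}^{-3}\,\delta_1^5\sum_{b\in U(a),\ b'\notin U(a)}e^{-h|a-b|/2-h|b-b'|/3}.
\]
For $j=0$ this is at most $\delta_1^2\kappa$. For $j\ge1$ we have $|a-b'|>R_j/2$, so it is at most $\delta_{j+1}^{-3}\kappa^2e^{-hR_j/12}\le\delta_{j+1}^5\kappa^2$. This proves (\ref{contr}).

The identity for $P$ is immediate from the definitions. The norm $\sup_a\sum_b|X(a,b)|e^{\frac23h\rho(a,b)}$ is submultiplicative. In this norm $K$ is at most $\frac12$ and $P$ is at most $\kappa\delta_{s+1}^{-3}$. Hence $G_\Lambda(z)=(I+K)^{-1}P$ exists and has norm at most $\delta_{s+1}^{-4}$. By Lemma \ref{geom},
\begin{align}\label{rhoexp}
e^{-\frac23h\rho(a,b)}\le e^{12hR_s-h|a-b|/2}.
\end{align}
Since $e^{12hR_s}=\delta_{s+1}^{-1200}$, (\ref{glue}) follows.
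\end{proof}

\subsection{Proof of Proposition \ref{msa}}
Let $j\ge1$ and assume the proposition up to $s=j-1$.

\smallskip
{\it Step 1: the set $Q_j$.} We are in the {\it double case} if $\|2\zeta_j+m\cdot\alpha\|\le10\delta_j$ for some $|m|\le2R_j$, and in the {\it simple case} otherwise. By (\ref{sep}), $m$ is unique. We define a closed disc $\D$ with center $z_0$ as follows.
\begin{itemize}
\item In the simple case, $z_0=\zeta_j$ and the radius is $5\delta_j$.
\item In the double case, $z_0$ is the point with $2z_0+m\cdot\alpha\in\Z$ and $|z_0-\zeta_j|\le5\delta_j$, and the radius is $10\delta_j$.
\end{itemize}
In both cases $\D$ contains $\Delta_j$. Put $\xi_+=\zeta_j$, and in the double case $\xi_-=2z_0-\zeta_j$. These points are at distance at least $5\delta_j$ from $\partial\D$.

Let $Q_j$ be the smallest set that contains $B(0,R_j)$, contains $B(m,R_j)$ in the double case, and has the following property: if $k\in Q_j$ and $(k,\sigma)$ is $i$-resonant at $z_0$ for some $1\le i<j$, then $k+\sigma Q_i\subset Q_j$.

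Every point of $Q_j$ is at $\rho$-distance zero from one of the initial balls. By Lemma \ref{geom} it is within $23R_{j-1}<R_j$ of that ball. Therefore $Q_j\subset B(0,2R_j)$ in the simple case and $Q_j\subset B(0,4R_j)$ in the double case. In the double case the map $(k,\sigma)\mapsto(m-k,-\sigma)$ preserves $\sigma(z_0+k\cdot\alpha)$ modulo $1$, so $Q_j=m-Q_j$. We then set $m_j=m$.

Assign the blocks $U(a)$ at the base point $z_0$. By construction, $U(a)\subset Q_j$ for all $a\in Q_j$. This assignment stays fixed while $z$ moves in $\D$.

\smallskip
{\it Step 2: regularity of the blocks.} For $z\in\D$ we have $|z-z_0|\le10\delta_j$. So the blocks of level less than $j-1$ are regular throughout $\D$. For a block $k+\sigma Q_{j-1}$ we have $\sigma(z+k\cdot\alpha)\in\Delta_{j-1}$ throughout $\D$. Suppose that it is not regular at $z\in\D$. By (\ref{attach}), one of its attached pairs satisfies
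\begin{align}\label{bad}
\|\sigma'(z+k'\cdot\alpha)-\zeta_j\|<\delta_j/2,\qquad k'\in Q_j .
\end{align}
If $\sigma'=1$, then $\|k'\cdot\alpha\|\le16\delta_j$, so $k'=0$ by (\ref{sep}). If $\sigma'=-1$, then $\|2\zeta_j+k'\cdot\alpha\|<|z-\zeta_j|+\delta_j/2$. This is impossible in the simple case, where $|k'|\le2R_j$. In the double case it gives $\|(k'-m)\cdot\alpha\|\le26\delta_j$, so $k'=m$.

Thus (\ref{bad}) implies that $(k',\sigma')=(0,1)$ and $|z-\xi_+|<\delta_j/2$, or that we are in the double case, $(k',\sigma')=(m,-1)$ and $|z-\xi_-|<\delta_j/2$. Everywhere else in $\D$, and in particular on $\partial\D$, Lemma \ref{param} applies to $\Lambda=Q_j$.

\smallskip
{\it Step 3: counting the zeros.} Let $\Pi(z)$ be the product of $D_U(z)$ over the distinct sets $U$ among the $U(a)$, $a\in Q_j$. We claim that $\Pi\det P$ is holomorphic in $\D$. Group the rows of $P$ according to $U(a)$, and take the Laplace expansion along these groups. Each nonzero term is a product containing one minor of $G_U$ for each $U$. By Jacobi's identity, such a minor is an entire function divided by $D_U$. This proves the claim.

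On $\partial\D$ we have
\[
(\Pi\det P)\,D_{Q_j}=\Pi\det(I+K).
\]
The function $\det(I+K)$ has winding number zero, because $I+tK$ is invertible for $0\le t\le1$. By the argument principle, $D_{Q_j}$ has at most as many zeros in $\D$ as $\Pi$ does.

Only blocks of level $j-1$ contribute zeros to $\Pi$. By (c) and (\ref{cov}), the zeros of one such block, counted with multiplicity, correspond to different entries of $Z_{j-1}$. The pair attached to such an entry satisfies (\ref{bad}). The two entries of one block give pairs of opposite signs, and by (\ref{attach}) a pair determines its block. So different zeros give different pairs. By Step 2, $D_{Q_j}$ has at most one zero in $\D$ in the simple case, and at most two in the double case. Each of them lies within $\delta_j/2$ of $\xi_+$ or $\xi_-$.

In the double case $D_{Q_j}(2z_0-z)=D_{Q_j}(z)$ by (\ref{cov}). So either there are no zeros, or there are two and they are symmetric about $z_0$. In both the simple and the double case, let $\zeta_{j+1}$ be a zero within $\delta_j/2$ of $\zeta_j$, or let $\zeta_{j+1}=\zeta_j$ if there are no zeros. Set $Z_j=(\zeta_{j+1})$ in the simple case and $Z_j=(\zeta_{j+1},2z_0-\zeta_{j+1})$ in the double case. This gives (a), (b) and the first part of (c).

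\smallskip
{\it Step 4: the estimate.} The function $G_{Q_j}(z;a,b)\prod_{\xi\in Z_j}(z-\xi)$ is holomorphic in $\D$. On $\partial\D$ we bound it using (\ref{glue}) and $|z-\xi|\le20\delta_j$. By the maximum principle, for $z$ as in (c),
\[
|G_{Q_j}(z;a,b)|\le\Big(\frac{40\delta_j}{\delta_{j+1}}\Big)^{\#Z_j}\delta_j^{-1204}e^{-h|a-b|/2}\le\delta_{j+1}^{-3}e^{-h|a-b|/2}.
\]
This completes the induction.\qed

\subsection{Proof of Theorem \ref{loc}}
Let $u\ne0$ be a polynomially bounded solution. All resonances are now taken at $z_0=\theta$.

\begin{lemma}\label{poisson}
Let $j\ge1$ and $N\ge R_j$. If no pair $(k,\sigma)$ with $k\in B(a,2N)$ is $j$-resonant, then
\[
|u_a|\le e^{12hR_{j-1}}\sup_{|b-a|>N}e^{-h|a-b|/2}|u_b| .
\]
\end{lemma}

\begin{proof}
Take $s=j-1$. For $a'\in B(a,N)$ the block $U(a')$ is regular at $\theta$. Otherwise (\ref{attach}) would give a $j$-resonant pair within $3R_{j-1}$ of $a'$. The equation for $u$ on $U(a')$ gives $u_{a'}=-\sum_bK(a',b)u_b$.

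The function $F(b)=|u_b|e^{-\frac23h\rho(a,b)}$ is bounded, by (\ref{rhoexp}). By (\ref{contr}) and the triangle inequality for $\rho$, $F(a')\le\frac12\sup F$ on $B(a,N)$. So $\sup F$ equals the supremum of $F$ outside this ball. Now use $F(a)=|u_a|$ and (\ref{rhoexp}).
\end{proof}

We claim that, for large $j$, at most one pair with $|k|\le6R_{j+1}$ satisfies
\begin{align}\label{near}
\|\sigma(\theta+k\cdot\alpha)-\zeta_j\|\le2\delta_j .
\end{align}
Two such pairs of the same sign coincide by (\ref{sep}). Two of opposite signs would give $\|2\theta+n\cdot\alpha\|\le4\delta_j$ with $|n|\le12R_{j+1}$. But by (\ref{phase}) this norm is at least $c(\theta)\delta_j^{1/2}$. The claim follows.

Choose $a$ with $u_a\ne0$. For $N=R_j$, the right side in Lemma \ref{poisson} tends to zero as $j\to\infty$. So for every large $j$ there is a $j$-resonant pair $(k_j,\sigma_j)$ with $|k_j-a|\le2R_j$. Both $(k_j,\sigma_j)$ and $(k_{j+1},\sigma_{j+1})$ satisfy (\ref{near}), so they coincide. Hence $k_j=k_*$ for all large $j$.

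Now let $a$ be any site with $|a|$ large. Put $N=|a|/4$ and choose $j$ with $R_j\le N<R_{j+1}$. The ball $B(a,2N)$ lies in $B(0,6R_{j+1})$ and does not contain $k_*$. By the claim it contains no $j$-resonant site. Since $R_{j-1}\le N/M$, Lemma \ref{poisson} gives $|u_a|\le e^{-h|a|/10}$.\qed

\subsection{Proof of the first parts of Theorems \ref{main} and \ref{width}}
The spectral measures of $\hH(\theta)$ are carried by the energies that admit a polynomially bounded solution; see \cite{han}. Condition (\ref{phase}) holds for a.e.\ $\theta$ by the Borel--Cantelli lemma. So Theorem \ref{loc} gives Anderson localization for a.e.\ $\theta$.

For Theorem \ref{main}, take $T=0$ and $h=C_0\gamma_0\ge1$. The hypothesis on $v$ becomes $\ln\lambda\ge5W+h$. This follows from $\ln\lambda\ge C\gamma_0$, because $\gamma_0\ge\frac12\ln2$.

For Theorem \ref{width}, choose $T$ with $\gamma_T\le h/C_0$ and let $\varepsilon_0=e^{-5W}$. Let $\mathcal R$ be the set of energies at which the cocycle is analytically reducible. It is an $F_\sigma$ set by Montel's theorem. By Lemma \ref{bloch}, it carries the spectral measures of $\hH(\theta)$ for a.e.\ $\theta$. By (\ref{dos}), $\cN(\mathcal R)=1$, and $\mathcal R$ carries the spectral measures of $H(x)$ for a.e.\ $x$. All solutions are bounded for $E\in\mathcal R$, so these measures are absolutely continuous. Finally, $L=0$ on $\mathcal R$, which is dense in $\Sigma$, so $L\equiv0$ on $\Sigma$ by continuity.\qed

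\section{Absence of eigenvalues. Proof of the second parts of Theorems \ref{main} and \ref{width}}\label{absection}

In this section $d\ge2$, $\hv(k)\ge0$ for all $k$, and $\hv(e_i)>0$ for the coordinate vectors $e_i$. In particular $\hv(-k)=\hv(k)$. Let
\[
A=2v(0)+5,\qquad p=\ln A+\max_i\ln^+\frac1{\hv(e_i)},\qquad J(k)=\sup_{k=l_1+\dots+l_n}\ \prod_{i=1}^n\frac{\hv(l_i)}A .
\]
The letters $c$ and $C$ denote absolute constants.

\begin{thm}\label{deloc}
Suppose that $J(k)\ge\varepsilon e^{-h|k|}$ for all $k\neq0$, where $0<\varepsilon\le1$ and $h>0$. If $L(E_*)=0$, then $\gamma_T(\alpha)\le200h$ for $T=Cp+100\ln(1/\varepsilon)$.
\end{thm}

\subsection{Preparation}
For $0<\eta\le1$ let
\[
G_x(\eta)=(E_*+\eta-H(x))^{-1},\qquad\hG_\theta(\eta)=(E_*+\eta-\hH(\theta))^{-1}.
\]
Both operators lie between $1/A$ and $1/\eta$. For $X\subset\Z^d$, let $\hG^X_\theta(\eta)$ be the corresponding resolvent with the sites of $X$ deleted.

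The matrices $H+A$ and $\hH+A$ have nonnegative entries. Expanding in their powers, we see that $G_x$ and $\hG_\theta$ have positive entries, that the entries of $\hG^X_\theta$ decrease as $X$ grows, and that
\begin{align}\label{mono}
\hG^X_\theta(\eta;k,l)\ge\hG^X_0(\eta';k,l)\qquad\text{if }\eta'\ge\eta+4\pi\|\theta\|.
\end{align}
If $\varphi\ge0$ and $((E_*+\eta-\hH(\theta))\varphi)_k\ge0$, then
\begin{align}\label{harnack}
A\varphi_k\ge\hv(k-l)\varphi_l\qquad\text{for all }l .
\end{align}

Identify $\psi\in\ell^2(\Z)$ with $f(\theta)=\sum\psi_ne(n\theta)$. Then
\[
(H(x)f)(\theta)=2\cos2\pi\theta\,f(\theta)+\sum_k\hv(k)e(k\cdot x)f(\theta+k\cdot\alpha),
\]
and the same expansion gives
\begin{align}\label{fourier}
(G_x(\eta)f)(\theta)=\sum_k\hG_\theta(\eta;0,k)\,e(k\cdot x)f(\theta+k\cdot\alpha).
\end{align}
Taking $f=1$ and $\theta=0$, and integrating in $x$, we get
\begin{align}\label{diag}
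\hG_0(\eta;0,0)=\sum_n\int G_x(\eta;n,0)\,dx\ge\int G_x(\eta;0,0)\,dx .
\end{align}

We also need the inequality
\begin{align}\label{invG}
\int\frac{dx}{G_x(\eta;0,0)}\le3A\,L(E_*+\eta).
\end{align}
To see it, let $\psi^\pm>0$ be the solutions at $E=E_*+\eta$ that decay at $\pm\infty$, and let $m_\pm=\psi^\pm_{\pm1}/\psi^\pm_0$. With $G=G_x(\eta;0,0)$ we have $m_++m_-+1/G=E-v(x)\le A$ and $\psi^-_1/\psi^-_0=m_++1/G$. The logarithms of $m_+$ and $m_++1/G$ have averages $-L(E)$ and $L(E)$. Therefore
\[
2L(E)=\int\ln\Big(1+\frac1{m_+G}\Big)\ge\int\ln\Big(1+\frac1{AG}\Big)\ge\frac{\ln2}A\int\frac1G .
\]

\subsection{Estimates at the spectral edge}
Let $\nu(s)=\cN([E_*-s,E_*])$. The following lemma squares the usual log-H\"older bound \cite{cs} at the edge. It is the only place where $d\ge2$ is used.

\begin{lemma}\label{logh}
$\nu(s)\le Cp^2/\ln^2(1/s)$ for $0<s<1$.
\end{lemma}

\begin{proof}
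Fix $\theta$ and let $\varphi=\hG_\theta(s;\cdot,0)$. By (\ref{harnack}), $\varphi_k\ge e^{-p}\varphi_l$ for neighbors $k,l$. Let $\mathcal P$ be the spectral projection of $\hH(\theta)$ onto $[E_*-s,E_*]$, and let $u$ be a unit vector in its range. Since $(E_*+s-\hH(\theta))\varphi\ge0$, the ground state representation gives
\[
\frac12\sum_{k,l}\hv(k-l)\varphi_k\varphi_l\Big|\frac{u_k}{\varphi_k}-\frac{u_l}{\varphi_l}\Big|^2\le\langle u,(E_*+s-\hH(\theta))u\rangle\le2s .
\]
Let $\Lambda=\{0,\dots,n-1\}^2\times\{0\}\subset\Z^d$. Summing along a shortest path from $0$ to $k\in\Lambda$, we obtain
\[
\Big|u_k-\frac{u_0}{\varphi_0}\varphi_k\Big|\le2n\,e^{2pn}(2se^p)^{1/2}.
\]
Let $\Pi$ be the projection onto $1_\Lambda\varphi$. The last bound shows that $\|(1-\Pi)1_\Lambda\mathcal P\|^2\le8n^4e^{5pn}s$. This operator has rank at most $n^2$, and $\Pi$ has rank one. Hence
\[
\sum_{k\in\Lambda}\mathcal P(k,k)=\|1_\Lambda\mathcal P\|_{HS}^2\le1+8n^6e^{5pn}s\le2\qquad\text{if }s\le e^{-14pn}.
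\]
Integration in $\theta$ gives $\nu(s)\le2/n^2$. Take $n=\lfloor\ln(1/s)/14p\rfloor$. If this is zero, the lemma is trivial.
\end{proof}

From now on we assume that $L(E_*)=0$.

\begin{lemma}\label{boost}
For $0<\eta\le\frac12$ we have $L(E_*+\eta)\le Cp^2/\ln(1/\eta)$. For $\eta\le e^{-Cp}$ we have $\hG_0(\eta;0,0)\ge\eta^{-1/7}$.
\end{lemma}

\begin{proof}
By the Thouless formula, $L(E_*+\eta)=\int\ln(1+\eta/s)\,d\nu(s)$. The region $s>\sqrt\eta$ contributes at most $\sqrt\eta$. If the integrand exceeds $y\ge1$, then $s<e^{-y}$. By Lemma \ref{logh},
\begin{align}\label{star}
L(E_*+\eta)\le\sqrt\eta+\int_0^\infty\min\Big(\nu(\sqrt\eta),\frac{Cp^2}{y^2}\Big)dy\le\sqrt\eta+Cp\,\nu(\sqrt\eta)^{1/2}.
\end{align}
Using Lemma \ref{logh} again gives the first statement.

For the second, we bound the right side of (\ref{diag}), which equals $\int d\nu(s)/(\eta+s)$. If $\nu(\sqrt\eta)\ge\eta^{1/3}$, it is at least $\frac12\eta^{-1/6}$. Otherwise $L(E_*+\eta)\le Cp\eta^{1/6}$ by (\ref{star}). Then (\ref{invG}) and the Cauchy--Schwarz inequality show that it is at least $c\eta^{-1/6}/(Ap)$. It remains to note that $A\le e^p$.
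\end{proof}

So the diagonal of the resolvent is large at a resonant site. We show next that two resonant sites are weakly coupled.

\begin{lemma}\label{weak}
Let $\delta\le e^{-Cp}$ and $\eta=\delta^{1/7}$. Let $X$ be a finite set of nonzero $k$ with $\|k\cdot\alpha\|\le2\delta$. Then
\[
t:=\sum_{k\in X}\hG_0(2\eta;0,k)\le e^{Cp}\delta^{1/7}.
\]
\end{lemma}

\begin{proof}
Assume $X\neq\emptyset$ and put $t_k=\hG_0(2\eta;0,k)$. The function $\sum_{k\in X}t_k(1-\cos2\pi k\cdot x)$ has mean $t$ and is at most $2t$. So it is at least $t/2$ on a set $\Omega\subset\T^d$ of measure at least $\frac13$.

Let $r=\eta/4\pi$ and $\tau=\lfloor r/(32\pi\delta)\rfloor$, so that $\tau\ge c\delta^{-6/7}$. Fix $x\in\Omega$. Let $\psi\ge0$ be the normalized top eigenvector of the restriction of $H(x)$ to $[-\tau,\tau]$, and let $f(\theta)=\sum\psi_ne(n\theta)$. Then
\begin{align}\label{twof}
\int_{\|\theta\|\le r}|f|^2\ge r,\qquad\|f(\cdot+k\cdot\alpha)-f\|_{L^2}\le4\pi\tau\delta\le\frac r8\quad(k\in X).
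\end{align}
The first inequality holds because $|f|^2$ and $(1-\|\theta\|/r)_+$ both have nonnegative Fourier coefficients, with means $1$ and $r$.

We apply (\ref{fourier}) to $f$ at the point $x$, and to $|f|$ at the point $0\in\T^d$. Since the resolvent is at most $1/\eta$, this gives
\[
\frac1\eta-\langle\psi,G_x(\eta)\psi\rangle\ge\sum_k\int\hG_\theta(\eta;0,k)\,b_k(\theta)\,d\theta,
\]
where
\[
b_k(\theta)=|f(\theta)||f(\theta+k\cdot\alpha)|-\operatorname{Re}\big(e(k\cdot x)\overline{f(\theta)}f(\theta+k\cdot\alpha)\big)\ge0 .
\]
Keep only $k\in X$ and $\|\theta\|\le r$. There $\hG_\theta(\eta;0,k)\ge t_k$ by (\ref{mono}). Also
\[
b_k(\theta)\ge(1-\cos2\pi k\cdot x)|f(\theta)|^2-2|f(\theta)||f(\theta+k\cdot\alpha)-f(\theta)| .
\]
By (\ref{twof}) and the choice of $\Omega$, we get $\langle\psi,G_x(\eta)\psi\rangle\le1/\eta-tr/4$. On the other hand $G_x(\eta)\ge1/\eta-(E_*-H(x))/\eta^2$. Therefore the restriction of $H(x)$ to $[-\tau,\tau]$ is at most $E_*-g$, where
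\[
g=\min\big(1,\eta^3t/16\pi\big).
\]

We claim that
\begin{align}\label{gtau}
g^{3/2}\tau\le CAp^2 .
\end{align}
Let $s=e^{-\sqrt g\,\tau/2}$. If $s>\frac12$ the claim is clear. Otherwise, consider the resolvent of the restriction at the energy $E_*+s$. Its entry $(0,0)$ is at most $1/g$. Its entries $(0,\pm\tau)$ are at most $2s/g$, by the Combes--Thomas argument with weight $e^{\pm\sqrt g\,n/2}$. Since $\|G_x(s)\|\le1/s$, the resolvent identity gives $G_x(s;0,0)\le5/g$ for $x\in\Omega$. By (\ref{invG}) and Lemma \ref{boost},
\[
\frac g{15}\le3A\,L(E_*+s)\le\frac{CAp^2}{\sqrt g\,\tau},
\]
which is (\ref{gtau}).

It follows that $g\le e^{Cp}\delta^{4/7}<1$. Hence $t=16\pi g\eta^{-3}\le e^{Cp}\delta^{1/7}$.
\end{proof}

\begin{lemma}\label{lower}
Let $\delta\le e^{-Cp}$, $\|\theta\|\le\delta$ and $0<s\le\delta$, and let $X$ be as in Lemma \ref{weak}. Then $\hG^X_\theta(s;0,0)\ge\delta^{-1/50}$.
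\end{lemma}

\begin{proof}
Let $\eta=\delta^{1/7}$. By (\ref{mono}) it is enough to bound $\hG^X_0(2\eta;0,0)$. By the Schur complement formula it equals $\hG_0(2\eta;0,0)-\langle\mathbf t,Y^{-1}\mathbf t\rangle$, where $\mathbf t=(t_k)_{k\in X}$ and $Y\ge1/A$ is the restriction of $\hG_0(2\eta)$ to $X$. By Lemmas \ref{boost} and \ref{weak}, this is at least $(2\eta)^{-1/7}-At^2\ge\delta^{-1/50}$.
\end{proof}

In the opposite direction, deleting a nearby site keeps the resolvent bounded.

\begin{lemma}\label{upper}
For $k\ne l$ and $0<s\le1$ we have $\hG_0^{\{l\}}(s;k,k)\le J(k-l)^{-2}$.
\end{lemma}

\begin{proof}
Let $\varphi=\hG_0(s;\cdot,k)$ and $u=\hG_0^{\{l\}}(s;\cdot,k)$, with $u_l=0$. Then
\[
(E_*+s-\hH(0))u=\delta_k-\mu\delta_l,\qquad\mu=\sum_m\hv(l-m)u_m .
\]
Pairing with $\varphi$ gives $0\le u_k=\varphi_k-\mu\varphi_l$. By (\ref{harnack}), $\varphi_l\ge J(k-l)\varphi_k$, so $\mu\le J(k-l)^{-1}$. Now apply (\ref{harnack}) to $u$ along a chain from $k$ to $l$, stopped at its first visit to $l$. This gives $\mu\ge J(k-l)u_k$. The two bounds on $\mu$ prove the lemma.
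\end{proof}

\subsection{Proof of Theorem \ref{deloc}}
Let $\Gamma$ be an animal and let $F=\{k\in\Gamma\setminus\{0\}:w(k)>T\}$. Fix $s>0$ smaller than $\|k\cdot\alpha\|$ for all $k\in F$. Enumerate $F$ as $k_1,\dots,k_n$ and put $k_0=0$. Repeated use of the Schur complement shows that
\begin{align}\label{minor}
\prod_{j=1}^n\hG_0^{\{k_0,\dots,k_{j-1}\}}(s;k_j,k_j)=\frac{\det\big(\hG_0(s;k,l)\big)_{k,l\in F\cup\{0\}}}{\hG_0(s;0,0)} .
\end{align}
So the product does not depend on the enumeration. This identity is familiar from the theory of loop-erased random walk \cite{ll}. We use it with two different enumerations.

First order $F$ by increasing $\|k\cdot\alpha\|$. Translate $k_j$ to the origin. The phase becomes $\theta=k_j\cdot\alpha$, and the deleted sites become nonzero vectors $k$ with $\|k\cdot\alpha\|\le2\|\theta\|$. By Lemma \ref{lower}, the $j$-th factor is at least $e^{w(k_j)/50}$.

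Next order $F$ by first visits along a tour of $\Gamma$, so that $\sum_j|k_j-k_{j-1}|\le2\#\Gamma$. Deleting only $k_{j-1}$ can only increase the $j$-th factor. By Lemma \ref{upper}, the product is at most $\varepsilon^{-2n}e^{4h\#\Gamma}$.

Comparing the two bounds, we obtain
\[
\sum_{k\in F}\big(w(k)-100\ln(1/\varepsilon)\big)\le200h\,\#\Gamma .
\]
Since $T\ge100\ln(1/\varepsilon)$, this gives $\gamma_T\le200h$.\qed

\subsection{Proof of the second parts of Theorems \ref{main} and \ref{width}}
It is enough to show that $L(E_*)>0$. Indeed, by continuity $L$ is then positive near $E_*$. Lemma \ref{bloch} excludes eigenvalues of $\hH(\theta)$ there for every $\theta$, and $H(x)$ has no absolutely continuous spectrum there for a.e.\ $x$.

In Theorem \ref{width} we have $J(k)\ge(\varepsilon/A)e^{-h|k|}$. By Theorem \ref{deloc}, $L(E_*)=0$ would imply $\gamma(\alpha)\le200h$, contrary to the assumption.

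In Theorem \ref{main}, if $\lambda<1$ then $L\ge\ln(1/\lambda)>0$ by Herman's bound \cite{her}. If $\lambda\ge1$, then $p=\ln(4d+5\lambda)$ and $J(k)\ge e^{-p|k|}$. So $L(E_*)=0$ would imply
\[
\gamma_0\le T+\gamma_T\le C\ln(4d+5\lambda).
\]
For suitable constants depending on $d$, this contradicts the assumption on $\lambda$.\qed

\section{The exponent $\gamma$. Proof of Theorem \ref{arith}}\label{arsection}

\subsection{Proof of (i)}
The inequality $\beta\le\gamma$ follows from (\ref{single}). Let $d=1$, $\beta<\infty$, and let $q_m$ be the denominators of the convergents of $\alpha$. Animals are intervals and $w$ is even, so we need to bound $\sum_{k=1}^n(w(k)-T)_+$.

Let $q=q_m\le n<q_{m+1}$. Cut $\{1,\dots,n\}$ into $\lfloor n/q\rfloor$ runs of length $q$ and a remainder, which contains no multiple of $q$. In each of these sets the points $k\alpha$ are $1/2q$-separated. So all but the one closest to $0$ contribute at most
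\[
\sum_{i\ge1}\big(\ln(4q/i)-T\big)_+\le4qe^{-T}.
\]
The closest point has $w\le\ln2q_{m+1}$. In the remainder it has $w\le\ln4n$, since either $q_{m+1}\le2n$, or $\|k\alpha\|\ge1/2q$ for all $k\le n$ not divisible by $q$. Altogether
\[
\frac1n\sum_{k=1}^n(w(k)-T)_+\le\frac{\ln2q_{m+1}}{q_m}+8e^{-T}+\frac{\ln4n}n .
\]
For large $n$ and $T$, the right side is at most $\beta+o(1)$. For bounded $n$ the left side vanishes when $T$ is large.\qed

\subsection{Proof of (ii)}
Let $N(y)$ be the least $|k|$ with $k\neq0$ and $w(k)\ge y-\ln2$. The points of an animal $\Gamma$ with $w>y$, together with $0$, are at mutual distance at least $N(y)$. Following a tour, we see that at most $2\#\Gamma/N(y)$ of them are nonzero. Hence $\gamma_T\le2\int_T^\infty dy/N(y)$. This tends to zero as $T\to\infty$, because
\[
\int_0^\infty\frac{dy}{N(y)}=\sum_{n\ge1}\frac{\ln2+\max_{0<|k|\le n}w(k)}{n(n+1)}<\infty .\qed
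\]

\subsection{Proof of (iii)}
Since $\alpha_2$ is Diophantine, there is $0<c\le\frac12$ such that $\{y\alpha_2:|y|\le Q^{1/4}\}$ is $Q^{-c}$-dense in $\T$ for large $Q$. Let $q_n$ be the denominators of $\alpha_1$. We have $\sum q_n^{-1}\ln q_{n+1}=\infty$, while $\sum q_n^{-1}\ln q_n<\infty$. So the first series still diverges when restricted to the $n$ with $q_{n+1}\ge q_n^4$. List these pairs $(q_n,q_{n+1})$ as $(s_i,Q_i)$, $i\ge1$, discarding enough of the first ones that $Q_1$ is large and $\sum Q_i^{-1/4}\le\frac14$. Note that $s_{i+1}\ge Q_i$ and $Q_{i+1}\ge Q_i^4$.

Fix $I$ and start with the segment from $0$ to $Ne_1$, where $N=Q_I$. We modify this path in steps $i=I,I-1,\dots,1$. Before step $i$ some horizontal segments of length at least $Q_i$ are {\it active}; initially the whole path is active.

At step $i$, cut each active segment into pieces of length $s_i\lfloor Q_i^{1/2}\rfloor\le Q_i^{3/4}$ and a shorter remainder, which becomes inactive. For a piece starting at $a$, choose $|y|\le Q_i^{1/4}$ with $\|(a+ye_2)\cdot\alpha\|\le Q_i^{-c}$. Translate the piece by $ye_2$ and reconnect both its ends vertically. Mark the sites
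\[
k=a+ye_2+js_ie_1,\qquad1\le j\le\lfloor Q_i^{1/2}\rfloor .
\]
They satisfy $\|k\cdot\alpha\|\le2Q_i^{-c}$, so $w(k)\ge\frac c2\ln Q_i$. They divide the translated piece into segments of length $s_i$, which are the new active segments. Marked sites remain on the path at all later steps.

The total active length stays at least $N(1-\sum Q_i^{-1/4})\ge N/2$. So at least $N/2s_i$ sites are marked at step $i$, and their first coordinates are distinct and positive. The vertical parts have total length at most $\sum4NQ_i^{-1/4}\le N$. Thus the final path is an animal with at most $3N$ points. As $\ln Q_i$ grows geometrically, each marked site has $w(k)\ge\frac c4\sum\ln Q_i$, the sum being over the steps at which it was marked. Therefore
\[
\gamma_0\ge\frac c{24}\sum_{i\le I}\frac{\ln Q_i}{s_i},
\]
which tends to infinity with $I$.\qed

\subsection{Proof of (iv)}
Let $\beta_n=t+1/n$ and let $q_1$ be a large power of $2$. Let $q_{n+1}$ be the least power of $2$ that is at least $e^{\beta_nq_n}$, and let $r_n$ be the least power of $3$ that is at least $q_n^{10}$. For $q_1$ large we have $q_{n+1}\ge q_n^{100}$ for all $n$. Set
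\[
\alpha_1=\sum_n\frac1{q_n},\quad\alpha_2=\sum_n\frac1{r_n},\quad\omega_n=\sum_{m>n}\frac1{q_m},\quad\tau_n=\frac1{\omega_n}\sum_{m>n}\frac1{r_m},\quad D_n=q_nr_n .
\]
Then $1\le q_{n+1}\omega_n\le2$ and $\tau_n\le2q_{n+1}^{-9}$. Since $w(q_ne_1)\ge\beta_nq_n-\ln2q_n$, we have $\beta(\alpha)\ge t$, and $\alpha_1$ is not Brjuno.

The $n$-th partial sums are reduced fractions with the coprime denominators $q_n$ and $r_n$. Hence for $k=(k_1,k_2)$,
\begin{align}\label{lattice}
\|k\cdot\alpha\|\ge\frac1{2D_n}\qquad\text{if }|k|<r_n\text{ and }k\notin q_n\Z\times\{0\}.
\end{align}
In particular $\alpha$ is rationally independent.

Call $k$ an {\it $n$-site} if $\|k\cdot\alpha\|<1/(D_nq_n)$, and let $P_n=1/(D_n\omega_n)$. We have $D_nk\cdot\alpha\equiv(k_1+\tau_nk_2)/P_n$ modulo $1$. So every $n$-site satisfies
\begin{align}\label{slab}
\dist(k_1+\tau_nk_2,P_n\Z)<P_n/q_n .
\end{align}
Let $\Gamma$ be an animal and let $N_n$ be the number of its nonzero $n$-sites. Fix $n_0$. We will show that
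\begin{align}\label{count}
\sum_{n\ge n_0}q_nN_n\le10\,\#\Gamma .
\end{align}
This suffices. Indeed, $y_n=\ln(D_nq_n)$ satisfies $y_{n+1}\le13\beta_nq_n$, so
\[
\sum_{k\in\Gamma\setminus\{0\}}(w(k)-y_{n_0})_+\le\sum_{n\ge n_0}y_{n+1}N_n\le130\beta_{n_0}\#\Gamma .
\]
Letting $n_0\to\infty$ gives $\gamma(\alpha)\le130t$.

To prove (\ref{count}), we collapse the strips (\ref{slab}) one level at a time. Let $F_n:\R\to\R$ be continuous, equal to $jP_n$ on each interval $|y-jP_n|\le3P_n/q_n$, $j\in\Z$, and linear between these intervals. Its Lipschitz constant is at most $1+12/q_n$, and $|F_n(y)-y|\le3P_n/q_n\le q_{n+1}/8$. Define
\[
\phi_{n_0}(k)=k_1,\qquad\phi_{n+1}(k)=F_n(\phi_n(k)+\tau_nk_2)-\tau_nk_2 .
\]
Then $|\phi_n(k)-k_1|\le q_n/4$.

Fix a tour of $\Gamma$, of length $\ell\le2\#\Gamma$, and let $V_n$ be the total variation of $\phi_n$ along it. The first visits to the $n$-sites, starting with $0$, delimit $N_n$ consecutive stretches of the tour. Let $S_n$ be the number of those of length less than $r_n$, which we call short. Then $N_n\le S_n+\ell/r_n$.

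By (\ref{lattice}), the endpoints of a short stretch differ by a nonzero multiple of $q_ne_1$. So $\phi_n$ varies by at least $q_n/2$ along it. By (\ref{slab}) and $P_n/q_n\ge r_n+q_n$, the function $\phi_n+\tau_nk_2$ stays in one interval of constancy of $F_n$ along a short stretch. So $\phi_{n+1}$ changes by at most $\tau_n$ at each of its steps. At any other step, $|\Delta\phi_{n+1}|\le(1+12/q_n)|\Delta\phi_n|+3\tau_n$. Hence
\[
V_{n+1}\le\Big(1+\frac{12}{q_n}\Big)\Big(V_n-\frac{q_nS_n}2\Big)+3\tau_n\ell,\qquad V_{n_0}\le\ell .
\]
Since $\sum(q_n^{-1}+\tau_n)$ is small, we get $V_n\le2\ell$ for all $n$. Summing the inequalities then gives $\sum q_nS_n\le4\ell$. Thus $\sum q_nN_n\le5\ell$, which proves (\ref{count}).\qed

\end{document}
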